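\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\X}{\mathsf X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
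\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dBL}{d_{\mathrm{BL}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Mixing without geometric control]{Mixing for damped stochastic wave equations without the geometric control condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove unique ergodicity and mixing in the energy space for the massive stochastic sine-Gordon equation on a closed negatively curved surface, with an arbitrary nonzero smooth damping coefficient. The same holds for the defocusing cubic wave equation when the undamped set lies in a disjoint union of discs and annuli. In both cases geodesics may avoid the damping forever, and three Brownian motions suffice. When such a geodesic exists, the convergence is not uniform on energy balls.

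The proof takes place in a Hilbert space adapted to the trapped rays, on which the linear flow is a strict contraction and the nonlinearity is compact. The compact part is removed by finite-dimensional Cameron--Martin shifts. For the cubic equation, a Morawetz multiplier that degenerates on the trapped set gives bounds on time averages, and these replace the usual Lyapunov inequality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A wave often loses energy in only a part of the medium, and the energy must be carried there along rays. For the linear damped wave equation on a closed manifold, the energy decays at a uniform exponential rate exactly when every geodesic enters the damped region. This is the geometric control condition \cite{Ra,RT,BLR}. When it fails, waves concentrated near a trapped ray keep their energy for arbitrarily long times. A decay rate then exists only for smoother data. It is logarithmic in general \cite{Le}, and faster when the trapped rays are unstable \cite{Ch,Sc}. On a negatively curved surface, every nonzero damping gives exponential decay with an arbitrarily small loss of derivatives \cite{Jin,DJN}.

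Under a random force, the counterpart of decay is convergence to a unique statistical steady state. For nonlinear waves with constant damping, this has been studied under noise acting on many or all modes \cite{BDP,Ma,GMR,To} and, recently, under degenerate noise \cite{LL}. Localized damping is treated in \cite{LWXZZ}, for bounded noise and under a multiplier condition which implies geometric control. In all these works the linear flow is uniformly exponentially stable. This property is used twice: it produces a Lyapunov function, and it contracts the high frequencies of the difference of two solutions. With trapped rays both uses fail, and the nonlinearity could transfer the injected energy to waves that are hardly damped. To our knowledge, neither existence nor uniqueness of a stationary measure was known in this situation.

We study this question for
\begin{align}\label{eq:wave}
 \partial_t^2u+a(x)\partial_tu+(1-\Delta)u+f(u)=\sum_{j=1}^mb_j(x)\dot W^j_t
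\end{align}
on a closed negatively curved surface $M$. Here $a\ge0$ and the $b_j$ are smooth, and the $W^j$ are independent Brownian motions.

Our main result states that \eqref{eq:wave} has a unique invariant measure, which is carried by smooth functions and attracts the law of every finite energy solution. For $f(u)=\lambda\sin u$ the only condition on the damping is $a\not\equiv0$. For $f(u)=u^3$ we assume that $\{a=0\}$ is contained in disjoint discs and annuli, which allows trapped closed geodesics. The condition on the noise does not involve $a$, $\lambda$ or the noise amplitude, and it can be met with $m=3$. Precise statements are given in Section~\ref{sec:setting}.

For degenerate noise, mixing is usually proved by cancelling the noncontracting part of the linearized dynamics with a perturbation of the noise \cite{HM,KNS}. We use the form of this method developed in \cite{LLL,LL,LLS}. There a compact defect is compensated by finitely many Cameron--Martin directions, using only density of the Malliavin range. In \cite{LLL,LLS} the remaining multiplier is controlled through the mean of its logarithm. The criterion of \cite{LLS} requires exponential Lyapunov inequalities of all polynomial orders, which we do not have for the cubic equation. We therefore prove a criterion that needs only almost sure bounds on time averages along one trajectory. A convexity observation keeps the cost of an unsuccessful step independent of the size of the compensator.

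In the energy space the linear flow is not a contraction modulo compact operators once a ray is trapped. We measure a state instead by the exponentially weighted norm of its entire future linear evolution. The decay estimate of \cite{DJN} places the resulting space between two nearby Sobolev spaces. The linear flow contracts this space, and the nonlinearity is compact on it because it gains more regularity than the decay estimate loses. Balancing this gain against this loss is also the basis of the work of Joly and Laurent \cite{JL} on the unforced equation.

The cubic equation needs an a priori bound for large data. A Morawetz multiplier controls the potential energy and the derivative transverse to a trapped geodesic, but not the tangential energy. What it does control is a Grushin quadratic form, and hence the $L^6$ norm. This is enough to start a bootstrap through the Duhamel formula, and to make the logarithm of the amplification uniformly integrable in time.

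We close with the limits of the result. No rate of convergence is proved, and Theorem~\ref{thm:main} shows that no rate can hold uniformly on energy balls when a ray is trapped. The cubic equation with an arbitrary damping region is not covered. Neither are flat geometries such as those of \cite{BH}, where the linear decay is only polynomial.

\section{Settings and main results}\label{sec:setting}

Throughout, $M$ is a closed, connected, oriented, smooth Riemannian surface of negative curvature, and $a\in C^\infty(M)$ satisfies $a\ge0$ and $a\not\equiv0$. The nonlinearity is either $f(u)=\lambda\sin u$ with $\lambda\ne0$, or $f(u)=u^3$. We write $b=(b_1,\dots,b_m)\in C^\infty(M;\R^m)$, and $\la\cdot,\cdot\ra$ denotes the $L^2$ pairing. Put
\begin{align*}
 \cH^s=H^{s+1}\times H^s,\qquad \cH=\cH^0,\qquad
 \norm{(u,v)}_\cH^2=\int_M|\nabla u|^2+u^2+v^2 .
\end{align*}
For $U=(u,v)$ and $\xi\in\R^m$, set
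\begin{align*}
 AU=(v,(\Delta-1)u-av),\qquad F(U)=(0,-f(u)),\qquad B\xi=(0,\xi\cdot b).
\end{align*}
The operator $A$ generates a group on each $\cH^s$, and $\norm{\e^{tA}}_{\cL(\cH)}\le1$ for $t\ge0$. Given a continuous driver $\omega$ with $\omega(0)=0$, we read \eqref{eq:wave} as
\begin{align}\label{eq:mild}
\begin{split}
 U_t&=\e^{tA}U_0+\int_0^t\e^{(t-s)A}F(U_s)\,\dd s+I_t(\omega),\\
 I_t(\omega)&=B\omega(t)+\int_0^t\e^{(t-s)A}AB\omega(s)\,\dd s .
\end{split}
\end{align}
The map $F$ is locally Lipschitz on $\cH$, and the energy of $U-I(\omega)$ obeys a linear Gronwall inequality. Thus \eqref{eq:mild} has a unique global solution $\Phi_t(U_0,\omega)$. It is continuous in all its arguments and bounded on bounded sets of them, and $\cH^s$ regularity with $s\ge0$ persists. These facts are standard. Taking $\omega=W$ defines a Feller semigroup $P_t$ on $\cH$.

\subsection{Saturation and elementary damping}

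The following condition on the noise is used for both nonlinearities.

\begin{definition}\label{def:sat}
The forcing is \emph{saturating} if $b(x)\ne0$ for all $x\in M$ and $b(x)\ne\pm b(y)$ whenever $x\ne y$.
\end{definition}

By the Stone--Weierstrass theorem, the even polynomials in a saturating $b$ are dense in $C(M)$. The next condition is needed only for the cubic equation.

\begin{definition}\label{def:elem}
The damping is \emph{elementary} if $\{a=0\}$ is covered by finitely many pairwise disjoint open sets, each diffeomorphic to a disc or an annulus.
\end{definition}

\begin{remark}
Any embedding of $M$ into $\{\xi\in\R^3:\xi_3>0\}$ is saturating. An elementary damping may vanish on a collar around a simple closed geodesic. Its support may also have arbitrarily small area, since it is enough that $a>0$ on a graph which cuts $M$ into discs and annuli.
\end{remark}

Let $O$ be one of the open sets in Definition~\ref{def:elem}. The image of $\pi_1(O)$ lies in an infinite cyclic subgroup of $\pi_1(M)$, so $O$ lifts isometrically to the corresponding cylindrical cover. This cover has global Fermi coordinates about its closed geodesic, in which the metric is $\dd\rho^2+J(\rho,\theta)^2\dd\theta^2$. We have $J=1$ and $\partial_\rho J=0$ at $\rho=0$, and the Jacobi equation gives $\partial_\rho^2J\ge cJ$. Hence, on compact sets,
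\begin{align}\label{eq:fermi}
 \operatorname{Hess}\rho=J\,\partial_\rho J\,\dd\theta^2,\qquad \rho\,\partial_\rho J\ge c\rho^2 .
\end{align}
The set $O\cap\{a=0\}$ is compact, because the covering sets are disjoint.

\subsection{Main theorem}

For probability measures on a Banach space, let $\dBL(\mu_1,\mu_2)$ be the supremum of $|\mu_1(\psi)-\mu_2(\psi)|$ over all $1$-Lipschitz functions $\psi$ with $|\psi|\le1$. In the theorem the Banach space is $\cH$.

\begin{theorem}\label{thm:main}
Assume that the forcing is saturating and that one of the following holds:
\begin{enumerate}
 \item[(a)] $f(u)=\lambda\sin u$;
 \item[(b)] $f(u)=u^3$ and the damping is elementary.
\end{enumerate}
Then $P_t$ has a unique invariant probability measure $\mu$ on $\cH$. It is concentrated on $C^\infty\times C^\infty$, and
\begin{align}\label{eq:mixing}
 \lim_{t\to\infty}\dBL\bigl(P_t(U,\cdot),\mu\bigr)=0\qquad\text{for every }U\in\cH .
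\end{align}
If some complete geodesic does not meet $\supp a$, then
\begin{align}\label{eq:nonuniform}
 \sup_{\norm U_\cH\le1}\dBL\bigl(P_t(U,\cdot),\mu\bigr)\ge1\qquad\text{for every }t\ge0 .
\end{align}
\end{theorem}

\section{A mixing criterion based on time averages}\label{sec:criterion}

Let $\X$ be a separable Banach space, continuously embedded in a separable Hilbert space $\HH$. Let $E=C_0([0,1];\R^m)$ carry the Wiener measure $\gamma$, and let $E_0$ be the Cameron--Martin space, with norm $|h|=\norm{\dot h}_{L^2}\ge\norm h_E$. We identify a driver $\omega$ on $[0,\infty)$ with the sequence $(\omega_n)_{n\ge0}$ of its increments on unit intervals.

Let $\Phi_t(U,\omega)$ be a continuous cocycle on $\X$ which depends only on $\omega|_{[0,t]}$. Write $\Phi=\Phi_1$, and let $P_t$ be the associated Markov semigroup. The \emph{reference trajectory} is $U^*_t=\Phi_t(0,\omega)$.

The first assumption describes one step of the dynamics in the norm of $\HH$.

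\begin{assumption}\label{ass:sc}
There are $S\in\cL(\HH)$ with $\norm S<1$, a Borel function $G:\X\times E\to[1,\infty)$, compact operators $K(U,\omega)$ on $\HH$, and operators $\cA(U,\omega)\in\cL(E_0,\HH)$ with the following properties. The maps $K$ and $\cA$ are norm continuous when $\X$ carries the topology of $\HH$, and $\norm K\le\e^G$. If $r=\norm{V-U}_\HH+|h|\le\e^{-G}$, then
\begin{align}\label{eq:onejet}
 \norm{\Phi(V,\omega+h)-\Phi(U,\omega)-(S+K)(V-U)-\cA h}_\HH\le\e^Gr^2 .
\end{align}
Here $G$, $K$ and $\cA$ are evaluated at $(U,\omega)$.
\end{assumption}

The second assumption takes the place of a Lyapunov function. Put $G_n=G(U^*_n,\omega_n)$.

\begin{assumption}\label{ass:avg}
There are $p>1$ and $\Lambda<\infty$ such that $\limsup_n n^{-1}\sum_{k<n}G_k^p\le\Lambda$ almost surely. For every $\varepsilon>0$ there is a set $\cC_\varepsilon\subset\X$, compact in $\HH$, such that almost surely
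\begin{align*}
 \limsup_{n\to\infty}n^{-1}\#\{k<n:U^*_k\notin\cC_\varepsilon\}\le\varepsilon .
\end{align*}
\end{assumption}

Nondegeneracy of the noise is required only on these compact sets.

\begin{assumption}\label{ass:dense}
For every $\varepsilon>0$ and $U\in\cC_\varepsilon$, the range of $\cA(U,\omega)$ is dense in $\HH$ for $\gamma$-almost every $\omega$.
\end{assumption}

The fourth assumption brings arbitrary trajectories close to the origin.

\begin{assumption}\label{ass:irr}
For every $r>0$, two independent trajectories with arbitrary initial states in $\X$ almost surely lie together in $\{\norm\cdot_\HH<r\}$ at infinitely many integer times.
\end{assumption}

The last one allows us to return to the topology of $\X$.

\begin{assumption}\label{ass:up}
For almost every $\omega$ the following holds. Let $V_t$ be a trajectory in $\X$ driven by $(\omega_n+h_n)_{n\ge0}$, where $h_n\in E_0$. If $\norm{V_n-U^*_n}_\HH+|h_n|$ decays exponentially, then $\norm{V_t-U^*_t}_\X\to0$.
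\end{assumption}

\begin{theorem}\label{thm:criterion}
Under Assumptions~\ref{ass:sc}--\ref{ass:up}, for all $U,V\in\X$,
\begin{align*}
 D(U,V):=\limsup_{t\to\infty}\dBL\bigl(P_t(U,\cdot),P_t(V,\cdot)\bigr)=0,
\end{align*}
where $\dBL$ refers to the norm of $\X$.
\end{theorem}

We first show that $D(0,V)$ is small when $\norm V_\HH$ is small. A submartingale argument then gives the theorem.

\subsection{Compensation of the compact part}

The next lemma is a variant of the finite-dimensional compensation in \cite{LLS}. Its second bound does not involve the size of the compensator. We give $\cC_\varepsilon\times E$ the metric of $\HH\times E$.

\begin{lemma}\label{lem:comp}
Let $\varepsilon,\kappa>0$. There are a finite-dimensional space $E_1\subset E_0$, a bounded Lipschitz map $R:\cC_\varepsilon\times E\to\cL(\HH,E_1)$, and an open set $\cO\subset\cC_\varepsilon\times E$ such that
\begin{gather*}
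 \gamma\{\omega:(U,\omega)\in\cO\}>1-\varepsilon\quad\text{for all }U\in\cC_\varepsilon,\\
 \norm{K+\cA R}\le\kappa\ \text{ on }\cO,\qquad
 \norm{K+\cA R}\le\kappa+\norm K\ \text{ on }\cC_\varepsilon\times E .
\end{gather*}
\end{lemma}

\begin{proof}
Let $z\in\cC_\varepsilon\times E$ be a point where $\cA(z)$ has dense range. Approximate $K(z)$ by an operator of finite rank, and approximate a basis of its range by vectors in the range of $\cA(z)$. This gives a finite rank operator $R_z:\HH\to E_0$ with $\norm{K(z)+\cA(z)R_z}<\kappa$. By continuity, $\norm{K+\cA R_z}<\kappa$ on a ball $B(z,2r_z)$.

Countably many balls $B(z_i,r_{z_i})$ cover all such points. Let $\cO^n$ be the union of the first $n$ of them. The functions $U\mapsto\gamma\{\omega:(U,\omega)\in\cO^n\}$ are lower semicontinuous, and they increase to $1$ by Assumption~\ref{ass:dense}. By compactness, one of them exceeds $1-\varepsilon$ on all of $\cC_\varepsilon$. Fix this $n$ and set $\cO=\cO^n$.

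Choose Lipschitz functions $\chi_i\ge0$, $i\le n$, which vanish outside $B(z_i,2r_{z_i})$ and satisfy $\sum\chi_i\le1$, with equality on $\cO$. For $R=\sum\chi_iR_{z_i}$ we have
\begin{align*}
 K+\cA R=\sum_i\chi_i\,(K+\cA R_{z_i})+\Bigl(1-\sum_i\chi_i\Bigr)K ,
\end{align*}
and both bounds follow.
\end{proof}

The resulting shifts are not adapted within a step. Their effect on the Wiener measure is controlled by the following standard estimate.

\begin{lemma}\label{lem:gauss}
Let $E_1\subset E_0$ have finite dimension. If $h:E\to E_1$ is bounded by $\eta\le1/2$ and is $\eta$-Lipschitz, then the law of $\omega+h(\omega)$ is within $C\eta$ of $\gamma$ in total variation. The constant depends only on $\dim E_1$.
\end{lemma}

\begin{proof}
Write $\omega=\xi+\omega^\perp$, where $\xi$ is a standard Gaussian vector in $E_1$ independent of $\omega^\perp$, and fix $\omega^\perp$. The map $\Theta(\xi)=\xi+h(\xi+\omega^\perp)$ is a bi-Lipschitz homeomorphism of $E_1$. Let $\phi$ be the Gaussian density. By a change of variables, the $L^1$ distance between $\phi$ and the density of $\Theta(\xi)$ equals $\int|\phi-(\phi\circ\Theta)\det D\Theta|$. This is at most $C\eta$.
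\end{proof}

\subsection{Asymptotic coupling near the origin}

We now apply the compensation at every step of the reference trajectory.

\begin{proposition}\label{prop:local}
As $r\downarrow0$, $\sup\{D(0,V):V\in\X,\ \norm V_\HH\le r\}\to0$.
\end{proposition}

\begin{proof}
We proceed in three steps.

\emph{Step 1: the multipliers.}
Put $\kappa=(1-\norm S)/3$ and $q=\norm S+2\kappa<1$. Choose $\varepsilon\in(0,1/2)$ so small that
\begin{align*}
 -2c:=(1-2\varepsilon)\log q+2(2\varepsilon)^{1-1/p}\Lambda^{1/p}<0 .
\end{align*}
Take $R$ and $\cO$ from Lemma~\ref{lem:comp}, and let $L$ bound $R$ and its Lipschitz constant. Call $k$ \emph{good} if $(U^*_k,\omega_k)\in\cO$. Set $\mathsf m_k=q$ for good $k$, and $\mathsf m_k=\e^{2G_k}$ otherwise.

Given the past, the event that $U^*_k\in\cC_\varepsilon$ and $k$ is not good has probability at most $\varepsilon$. By Assumption~\ref{ass:avg} and the strong law for bounded martingale differences, the indices that are not good have upper density at most $2\varepsilon$. H\"older's inequality then gives
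\begin{align*}
 \limsup_{n\to\infty}\frac1n\sum_{k<n}\log\mathsf m_k\le-2c
\end{align*}
almost surely. Moreover $G_n=O(n^{1/p})$. Therefore
\begin{align*}
 C_*=\sup_{n\ge0}\e^{cn+G_n}\prod_{k<n}\mathsf m_k<\infty\qquad\text{almost surely}.
\end{align*}
This random variable depends only on the reference trajectory and its driver.

\emph{Step 2: contraction.}
Let $\norm V_\HH\le r$, where $(1+L)^2r^{1/2}\le\kappa$. Define recursively $V_0=V$, $Z_n=V_n-U^*_n$ and $V_{n+1}=\Phi(V_n,\omega_n+h_n)$, with
\begin{align*}
 h_n=\begin{cases}
 R(U^*_n,\omega_n)Z_n,&\text{if }U^*_n\in\cC_\varepsilon\text{ and }\norm{Z_n}_\HH\le r^{1/2}\e^{-cn},\\
 0,&\text{otherwise}.
 \end{cases}
\end{align*}
We claim that on the event $\Omega_r=\{C_*r^{1/2}\le1\}$,
\begin{align}\label{eq:induction}
 \norm{Z_n}_\HH\le r\prod_{k<n}\mathsf m_k\le r^{1/2}\e^{-cn-G_n}\qquad\text{for all }n .
\end{align}
The second inequality follows from the definition of $\Omega_r$, and the first is clear for $n=0$.

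Suppose that \eqref{eq:induction} holds at $n$. Then the second condition in the definition of $h_n$ is met, and $\norm{Z_n}_\HH+|h_n|\le(1+L)\norm{Z_n}_\HH\le\e^{-G_n}$. The error in \eqref{eq:onejet} is at most
\begin{align*}
 (1+L)^2\e^{G_n}\norm{Z_n}_\HH^2\le\kappa\norm{Z_n}_\HH .
\end{align*}
By Lemma~\ref{lem:comp}, $\norm{Z_{n+1}}_\HH\le q\norm{Z_n}_\HH$ if $n$ is good. In every case $\norm{Z_{n+1}}_\HH\le(q+\e^{G_n})\norm{Z_n}_\HH\le\e^{2G_n}\norm{Z_n}_\HH$. This proves \eqref{eq:induction}. By Assumption~\ref{ass:up}, $\norm{V_t-U^*_t}_\X\to0$ almost surely on $\Omega_r$.

\emph{Step 3: the law of the shifted driver.}
Given $\omega_0,\dots,\omega_{n-1}$, the shift $h_n$ is a function of $\omega_n$. Its supremum and its Lipschitz constant are at most $Lr^{1/2}\e^{-cn}$. Let $\nu_n$ be the law of $(\omega_k+h_k)_{k<n}$. Lemma~\ref{lem:gauss} gives
\begin{align*}
 \norm{\nu_{n+1}-\nu_n\otimes\gamma}_{\rm TV}\le Cr^{1/2}\e^{-cn}.
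\end{align*}
Summing in $n$, we find that the law of $V_t$ is within $Cr^{1/2}$ of $P_t(V,\cdot)$ in total variation, uniformly in $t$. Hence $D(0,V)\le Cr^{1/2}+2\Prob(\Omega_r^c)$, which tends to zero with $r$.
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $U_n$ and $V_n$ be independent trajectories issued from $U$ and $V$. The function $D$ is Borel and bounded by $2$. The Markov property and the reverse Fatou lemma give $D(U,V)\le\E D(U_1,V_1)$. Thus $D(U_n,V_n)$ is a bounded submartingale, and it converges almost surely.

Fix $\eta>0$. By Proposition~\ref{prop:local} and the triangle inequality, there is $r>0$ such that $D\le\eta$ when both arguments have $\HH$-norm less than $r$. By Assumption~\ref{ass:irr}, the limit of $D(U_n,V_n)$ is at most $\eta$. Hence $D(U,V)\le\eta$.
\end{proof}

\section{Mixing for the damped wave equation}\label{sec:wave}

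We verify the assumptions of Section~\ref{sec:criterion} with $\X=\cH$, under the hypotheses of Theorem~\ref{thm:main}. The linear decay estimate and the bounds on time averages are proved in Appendix~\ref{app}. Put
\begin{align*}
 g(u)=1\ \text{ in case (a)},\qquad g(u)=1+\norm u_{L^5}^2\ \text{ in case (b)}.
\end{align*}

\subsection{The adapted space and the stable--compact structure}

By Lemma~\ref{lem:linear}, we may fix $\beta>0$ such that $\norm{\e^{tA}}_{\cL(\cH^{-1/10},\cH^{-1/5})}\le C\e^{-2\beta t}$. Let $\HH$ be the completion of $\cH$ in the Hilbert norm
\begin{align}\label{eq:adapted}
 \norm U_\HH^2=\int_0^\infty\e^{2\beta t}\norm{\e^{tA}U}_{\cH^{-1/5}}^2\,\dd t .
\end{align}
The decay estimate bounds this norm from above. The group property on $0\le t\le1$ bounds it from below. A change of variables in \eqref{eq:adapted} gives the contraction. Thus
\begin{align}\label{eq:H}
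 \cH^{-1/10}\hookrightarrow\HH\hookrightarrow\cH^{-1/5},\qquad
 \norm{\e^{tA}}_{\cL(\HH)}\le\e^{-\beta t}\quad(t\ge0).
\end{align}
In particular, the embedding $\cH\hookrightarrow\HH$ is compact, and closed balls of $\cH$ and of $\cH^3$ are compact in $\HH$.

The following proposition verifies Assumption~\ref{ass:sc}.

\begin{proposition}\label{prop:sc}
Let $u(t)$ be the first component of $\Phi_t(U,\omega)$. If $C_0$ is large enough, then Assumption~\ref{ass:sc} holds with
\begin{align*}
 S=\e^A,\qquad G(U,\omega)=C_0\int_0^1g(u(t))\,\dd t .
\end{align*}
Moreover, if $V\in\cH$, $k\in E$ and $r=\norm{V-U}_\HH+\norm k_E\le\e^{-G}$, then
\begin{align}\label{eq:lip}
 \sup_{t\le1}\norm{\Phi_t(V,\omega+k)-\Phi_t(U,\omega)}_\HH\le\e^Gr .
\end{align}
\end{proposition}

\begin{proof}
The first component of any $Z\in\HH$ lies in $H^{4/5}\hookrightarrow L^{10}$. H\"older's inequality gives
\begin{align}\label{eq:F}
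\begin{split}
 \norm{DF(U)Z}_\cH&\le Cg(u)\norm Z_\HH,\\
 \norm{F(U+Z)-F(U)-DF(U)Z}_\cH&\le C\bigl(g(u)+\norm Z_\HH\bigr)\norm Z_\HH^2 .
\end{split}
\end{align}
It also shows that $DF$ is continuous from $\HH$ to $\cL(\HH,\cH)$.

Put $\bar g=\int_0^1g(u(t))\,\dd t\ge1$, and let $Z_t$ be the difference in \eqref{eq:lip}. As long as $\norm{Z_t}_\HH\le1$, \eqref{eq:mild}, \eqref{eq:H} and \eqref{eq:F} give
\begin{align*}
 \norm{Z_t}_\HH\le Cr+C\int_0^tg(u(s))\norm{Z_s}_\HH\,\dd s .
\end{align*}
Hence $\norm{Z_t}_\HH\le\e^{C_1\bar g}r$. If $C_0>C_1$, this bound stays below $1$, so it holds on all of $[0,1]$. This proves \eqref{eq:lip}.

Write $U_t=\Phi_t(U,\omega)$, and let $\Gamma_{s,t}$ be the propagator on $\HH$ of $\dot Z=AZ+DF(U_t)Z$. Its norm is at most $\e^{C\bar g}$. Define
\begin{align*}
 K=\Gamma_{0,1}-\e^A=\int_0^1\e^{(1-s)A}DF(U_s)\Gamma_{0,s}\,\dd s,\qquad
 \cA h=\int_0^1\Gamma_{s,1}B\dot h(s)\,\dd s .
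\end{align*}
By \eqref{eq:F}, $K$ maps $\HH$ boundedly into $\cH$, so it is compact on $\HH$. The norm continuity of $K$ and $\cA$ follows from \eqref{eq:lip} and the continuity of $DF$.

Finally, take $k=h\in E_0$. The difference between $Z_t$ and its linear approximation solves the linearized equation with zero initial value. By \eqref{eq:F}, the source has norm at most $Cg(u(t))\e^{2C_1\bar g}r^2$. This gives \eqref{eq:onejet} and $\norm K\le\e^G$ for $C_0$ large.
\end{proof}

\subsection{Density of the Malliavin range}

Only smooth reference states occur in the criterion, so a pathwise argument is available. It uses quadratic variation with nonadapted coefficients, as in \cite{MP}.

\begin{proposition}\label{prop:dense}
For $\gamma$-almost every $\omega$ and every $U\in\cH^3$, the range of $\cA(U,\omega)$ is dense in $\cH$, and hence in $\HH$.
\end{proposition}

\begin{proof}
Fix $\omega$ such that the dyadic quadratic covariation of $\omega^i$ and $\omega^j$ on $[0,t]$ equals $\delta_{ij}t$ for all $t$. If $\alpha_0,\dots,\alpha_m\in C^1[0,1]$, then $\alpha_0+\sum_j\alpha_j\omega^j$ has quadratic variation $\int_0^1\sum_{j\ge1}\alpha_j^2$. Therefore
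\begin{align}\label{eq:qv}
 \alpha_0+\sum_j\alpha_j\omega^j\in C^1\quad\Longrightarrow\quad\alpha_1=\dots=\alpha_m=0 .
\end{align}

\emph{Step 1: the adjoint equation.}
Let $\ell\in\cH^*$ annihilate the range of $\cA$. Write
\begin{align*}
 \ell(w,w')=\la\varphi_0,w'+aw\ra-\la\varphi_1,w\ra,\qquad\varphi_0\in L^2,\quad\varphi_1\in H^{-1}.
\end{align*}
Let $\varphi\in C([0,1];L^2)\cap C^1([0,1];H^{-1})\cap C^2([0,1];H^{-2})$ solve
\begin{align}\label{eq:adjoint}
 \ddot\varphi-a\dot\varphi+(1-\Delta)\varphi+f'(u)\varphi=0,\qquad(\varphi,\dot\varphi)(1)=(\varphi_0,\varphi_1).
\end{align}
Then $\ell(\cA h)=\sum_j\int_0^1\dot h^j\la\varphi,b_j\ra\,\dd t$. Hence $\la\varphi,b_j\ra\equiv0$ for all $j$. We must show that $\varphi\equiv0$.

\emph{Step 2: two rules.}
We have $u\in C([0,1];H^4)\cap C^1([0,1];H^3)$ and $\dot u=\tilde v+\omega\cdot b$, with $\tilde v\in C^1([0,1];H^2)$. For $Q\in C^\infty(M\times\R)$, write $Q(u)$ for the function $x\mapsto Q(x,u(t,x))$, and put $Q'=\partial_uQ$. Then
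\begin{align*}
 \frac{\dd}{\dd t}\la\varphi,Q(u)\ra
 =\la\dot\varphi,Q(u)\ra+\la\varphi,Q'(u)\tilde v\ra+\sum_j\omega^j\la\varphi,Q'(u)b_j\ra .
\end{align*}
Each pairing on the right is $C^1$ in time. In particular $\la\varphi,Q(u)\ra\in C^1$, and \eqref{eq:qv} gives the first rule:
\begin{align}\label{eq:rule1}
 \la\varphi,Q(u)\ra\in C^2\quad\Longrightarrow\quad\la\varphi,Q'(u)b_j\ra\equiv0\ \text{ for all }j .
\end{align}

For $\psi\in C^\infty(M)$, equation \eqref{eq:adjoint} reads
\begin{align*}
 \la\ddot\varphi,\psi\ra=\la\dot\varphi,a\psi\ra-\la\varphi,(1-\Delta)\psi\ra-\la\varphi,f'(u)\psi\ra .
\end{align*}
The right side is $C^1$, so $\la\varphi,\psi\ra\in C^3$ for every smooth $\psi$. If $\la\varphi,\psi\ra\equiv0$, the same identity shows that $\la\varphi,f'(u)\psi\ra\in C^2$. Repeated use of \eqref{eq:rule1} gives the second rule:
\begin{align}\label{eq:rule2}
 \la\varphi,\psi\ra\equiv0\quad\Longrightarrow\quad
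 \la\varphi,f^{(k+1)}(u)\,\psi\,b_{j_1}\cdots b_{j_k}\ra\equiv0\quad\text{for all }k\ge1 .
\end{align}

\emph{Step 3: saturation.}
For $f(u)=u^3$, take $k=2$ in \eqref{eq:rule2} and iterate, starting from $\psi=b_i$. We find that $\varphi b_i$ is orthogonal to every even polynomial in $b$. Thus $\varphi b_i=0$ for all $i$, and $\varphi=0$ because $b$ has no zeros.

For $f(u)=\lambda\sin u$, take $\psi=b_i$. Odd and even values of $k$ show, respectively, that $\varphi\,b_ib_j\sin u$ and $\varphi\,b_ib_jb_l\cos u$ are orthogonal to every even polynomial in $b$. Hence $\varphi\sin u=\varphi\cos u=0$, and again $\varphi=0$.
\end{proof}

\subsection{Irreducibility}

In the cubic case, the unforced equation brings every solution to rest. The proof combines asymptotic compactness with unique continuation, following the scheme of \cite{JL}.

We use H\"ormander's theorem \cite[Theorem~28.3.4]{Ho} in the following form. Let $w$ be a smooth solution of $(\partial_t^2-\Delta+q)w=0$, with $q$ bounded. Suppose that near a point $z_0$ it vanishes on $\{\psi>\psi(z_0)\}$, where $\psi$ is smooth. Suppose also that the level set of $\psi$ is noncharacteristic at $z_0$, and that $\psi$ has positive second derivative at $z_0$ along every null geodesic tangent to this level set there. Then $w$ vanishes near $z_0$.

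\begin{lemma}\label{lem:rest}
In case \textup{(b)}, $\Phi_t(U,0)\to0$ in $\cH$ for every $U\in\cH$.
\end{lemma}

\begin{proof}
The energy $\cE(U)=\frac12\norm U_\cH^2+\frac14\int u^4$ decreases at the rate $\int a\dot u^2$, so the solution is bounded in $\cH$. By Lemma~\ref{lem:linear} and \eqref{eq:products}, the Duhamel term is bounded in $\cH^{1/8}$, while $\e^{tA}U\to0$. The trajectory is therefore precompact in $\cH$.

Each limit point lies on a bounded solution $\bar U=(\bar u,\partial_t\bar u)$, defined for all $t\in\R$, with constant energy. It satisfies $\bar U_t=\int_{-\infty}^t\e^{(t-s)A}F(\bar U_s)\,\dd s$. By Lemma~\ref{lem:linear} and \eqref{eq:products}, it is bounded in every $\cH^s$. The smooth function $w=\partial_t\bar u$ vanishes on $\{a>0\}$ and solves $(\partial_t^2-\Delta+1+3\bar u^2)w=0$.

Let $O$ be one of the sets in Definition~\ref{def:elem}. Lift $w|_O$ and the potential to the cylindrical cover, and extend them by zero. The equation still holds, and $w$ is supported in $\{|\rho|\le\rho_1\}$ for some $\rho_1$.

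Suppose that $w\not\equiv0$. After a time translation and a reflection of $\rho$, we may assume that $w\ne0$ at a point with $t=0$ and $\rho=\rho_0>0$. For $\varepsilon>0$, the function $\psi=\rho-\varepsilon t^2$ attains its maximum on $\supp w$ at some point $z_0$. At this point $\rho_0\le\rho\le\rho_1$ and $|\partial_t\psi|^2\le4\varepsilon\rho_1$. For small $\varepsilon$ the level set is thus noncharacteristic.

A null geodesic $(t,x(t))$ tangent to the level set at $z_0$ has $|\dot x|=1$ and $\dot\rho=2\varepsilon t$. By \eqref{eq:fermi}, along this geodesic
\begin{align*}
 \ddot\psi=\frac{\partial_\rho J}{J}(1-\dot\rho^2)-2\varepsilon\ge c\rho_0(1-4\varepsilon\rho_1)-2\varepsilon>0
\end{align*}
for small $\varepsilon$. H\"ormander's theorem gives $z_0\notin\supp w$, a contradiction. Hence $w\equiv0$ on $M$. Then $(1-\Delta)\bar u+\bar u^3=0$, so $\bar u=0$.
\end{proof}

The sine-Gordon equation may have many equilibria. In that case we use a rapidly oscillating driver to average out the nonlinearity.

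\begin{proposition}\label{prop:access}
For all $R,r>0$ there is an integer $T$ such that
\begin{align*}
 \inf_{\norm U_\cH\le R}P_T\bigl(U,\{\norm\cdot_\HH<r\}\bigr)>0 .
\end{align*}
\end{proposition}

\begin{proof}
The ball $\mathbb B=\{\norm U_\cH\le R\}$ is compact in $\HH$. By \eqref{eq:lip}, $\Phi_T$ is jointly continuous in the state and the driver for the topology of $\HH$. The Wiener measure has full support. It is therefore enough to find $T$ and one driver $\omega$ with $\norm{\Phi_T(U,\omega)}_\HH<r$ for all $U\in\mathbb B$.

\emph{Case \textup{(b)}.}
Take $\omega=0$. Since $\norm{F(U)}_\HH\le C\norm U_\HH^3$, \eqref{eq:H} and Gronwall's inequality show that $\{\norm\cdot_\HH<r\}$ is forward invariant for small $r$. By Lemma~\ref{lem:rest}, every trajectory enters this open set. Compactness of $\mathbb B$ gives a common time $T$.

\emph{Case \textup{(a)}.}
Define $\zeta:\R\to\R^m$ by $\zeta_j(\tau)=\cos2\pi j\tau-\cos2\pi(j+m)\tau$. This function is $1$-periodic and has mean zero, and $\zeta(0)=\zeta'(0)=0$. For each $x$, the trigonometric polynomial $\zeta\cdot b(x)$ is not constant, because $b(x)\ne0$. It therefore pushes Lebesgue measure forward to an absolutely continuous measure. By the Riemann--Lebesgue lemma and dominated convergence,
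\begin{align*}
 \Theta_N(x)=\int_0^1\e^{\ii N\zeta(\tau)\cdot b(x)}\,\dd\tau\longrightarrow0\quad\text{in }L^2(M)\quad\text{as }N\to\infty .
\end{align*}

For an integer $n$, put $\sigma(t,x)=N\zeta(nt)\cdot b(x)$ and $\omega(t)=Nn\zeta'(nt)$. The force in \eqref{eq:wave} is then $\partial_t^2\sigma$. The pair $Z=(w,w')=(u-\sigma,\ \dot u-\dot\sigma+a\sigma)$ equals $\Phi_t(U,\omega)$ at integer times, and it solves
\begin{align*}
 \dot Z=AZ+\bigl(-a\sigma,\ a^2\sigma-(1-\Delta)\sigma\bigr)-\lambda\bigl(0,\operatorname{Im}(\e^{\ii w}\e^{\ii\sigma})\bigr).
\end{align*}
Fix $T$ and $N$. Then $Z$ is bounded in $\cH$ on $[0,T]$, uniformly in $n$ and $U\in\mathbb B$. Hence $w$ is uniformly Lipschitz in time with values in $L^2$. The map $s\mapsto\e^{sA}\in\cL(\cH,\HH)$ is norm continuous, since the embedding is compact.

In the Duhamel formula for $Z_T$, we may therefore freeze $w(s)$ and $\e^{(T-s)A}$ on each period of $\sigma$. The error tends to zero as $n\to\infty$. The terms linear in $\sigma$ then integrate to zero, and $\e^{\ii\sigma}$ is replaced by $\Theta_N$. By \eqref{eq:H},
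\begin{align*}
 \limsup_{n\to\infty}\sup_{U\in\mathbb B}\norm{\Phi_T(U,\omega)}_\HH\le C\e^{-\beta T}R+C|\lambda|\beta^{-1}\norm{\Theta_N}_{L^2},
\end{align*}
with $C$ independent of $T$ and $N$. Choose $T$ and $N$ large, and then $n$ large.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:sc} gives Assumption~\ref{ass:sc}. By Jensen's inequality and Proposition~\ref{prop:morawetz}, the first part of Assumption~\ref{ass:avg} holds with $p=5/4$. By Proposition~\ref{prop:tame}, the second part holds with $\cC_\varepsilon$ a large closed ball of $\cH^3$. Proposition~\ref{prop:dense} then gives Assumption~\ref{ass:dense}.

Consider two independent trajectories. By Proposition~\ref{prop:tame}, there is $R$ such that each of them lies in $\{\norm\cdot_\cH\le R\}$ on a set of integer times of lower density at least $2/3$. They are thus in this ball together infinitely often. Proposition~\ref{prop:access} and the conditional Borel--Cantelli lemma give Assumption~\ref{ass:irr}.

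We next check Assumption~\ref{ass:up}. Since $G_n=o(n)$, \eqref{eq:lip} shows that $\norm{V_t-U^*_t}_\HH$ decays exponentially in continuous time. By Proposition~\ref{prop:tame}, $\norm{U^*_t}_\HH$ grows at most polynomially, and hence so does $\norm{V_t}_\HH$. By \eqref{eq:F}, $F(V_t)-F(U^*_t)$ decays exponentially in $\cH$. By \eqref{eq:products}, it grows at most polynomially in $\cH^{1/4}$. By interpolation, it decays exponentially in $\cH^{1/8}$.

Let $\dot h$ be the concatenation of the $\dot h_n$. Lemma~\ref{lem:linear} gives
\begin{align*}
 \norm{V_t-U^*_t}_\cH\le\norm{\e^{tA}V_0}_\cH
 +C\int_0^t\e^{-c(t-s)}\bigl(\norm{F(V_s)-F(U^*_s)}_{\cH^{1/8}}+|\dot h(s)|\bigr)\dd s\longrightarrow0 .
\end{align*}
All the hypotheses of Theorem~\ref{thm:criterion} are now verified.

Let $\mu$ be the invariant measure of Proposition~\ref{prop:tame}. Since
\begin{align*}
 \dBL\bigl(P_t(U,\cdot),\mu\bigr)\le\int\dBL\bigl(P_t(U,\cdot),P_t(V,\cdot)\bigr)\,\mu(\dd V),
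\end{align*}
dominated convergence gives \eqref{eq:mixing}. Uniqueness follows from \eqref{eq:mixing}.

Finally, suppose that a geodesic avoids $\supp a$, and fix $t$. Gaussian beams along this geodesic give a weakly null sequence $U^k\in\cH$ with $\norm{U^k}_\cH=1$ and $\norm{\e^{tA}U^k}_\cH\to1$; see \cite{Ra,Le}. For each $\omega$, the vectors $\Phi_t(U^k,\omega)-\e^{tA}U^k$ are bounded in $\cH^{1/4}$, and hence precompact in $\cH$.

Let $\Pi_n$ be orthogonal projections of finite rank in $\cH$ which converge strongly to the identity. Put $\psi_n(V)=\min\{1,\norm{(1-\Pi_n)V}_\cH\}$. By Fatou's lemma, $\liminf_kP_t\psi_n(U^k)\to1$ as $n\to\infty$, whereas $\mu(\psi_n)\to0$. This proves \eqref{eq:nonuniform}.
\end{proof}

\appendix
\section{Analytic estimates for the damped wave equation}\label{app}

\subsection{Linear decay with loss of derivatives}

We use the following theorem of Dyatlov, Jin and Nonnenmacher \cite{DJN}, proved in \cite{Jin} for constant curvature. Let $M$ and $a$ be as in Section~\ref{sec:setting}, and let $\delta>0$. There are $C,c>0$ such that every solution of $\partial_t^2u+a\partial_tu-\Delta u=0$ satisfies
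\begin{align}\label{eq:DJN}
 \norm{\nabla u(t)}_{L^2}+\norm{\partial_tu(t)}_{L^2}\le C\e^{-ct}\norm{(u,\partial_tu)(0)}_{\cH^\delta},\qquad t\ge0 .
\end{align}
The next lemma adds the mass term.

\begin{lemma}\label{lem:linear}
The operators $\e^{tA}$, $t\ge0$, are uniformly bounded on each $\cH^s$, and they tend strongly to zero on $\cH$. For $s<s'$ there are $C,c>0$ such that
\begin{align}\label{eq:linear}
 \norm{\e^{tA}}_{\cL(\cH^{s'},\cH^s)}\le C\e^{-ct},\qquad t\ge0 .
\end{align}
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$. Let $A_0(u,v)=(v,\Delta u-av)$, and put
\begin{align*}
 \Pi(u,v)=\Bigl(\frac{\int(v+au)}{\int a},\,0\Bigr),\qquad A_1=A_0-\Pi .
\end{align*}
The projection $\Pi$ satisfies $\Pi A_0=A_0\Pi=0$. On $\ker\Pi$, the Poincar\'e inequality bounds the norm of $\cH$ by $C(\norm{\nabla u}_{L^2}+\norm v_{L^2})$. By \eqref{eq:DJN}, the operator $\e^{tA_1}=\e^{-t}\Pi+\e^{tA_0}(1-\Pi)$ decays like $\e^{-2\beta_1t}$ from $\cH^\delta$ to $\cH$, for some $\beta_1>0$.

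Let $\HH_1$ be the completion of $\cH^\delta$ in the norm $(\int_0^\infty\e^{2\beta_1t}\norm{\e^{tA_1}U}_\cH^2\,\dd t)^{1/2}$. As in \eqref{eq:H}, we have $\cH^\delta\hookrightarrow\HH_1\hookrightarrow\cH$, and $\e^{tA_1}$ is an exponentially stable strongly continuous semigroup on $\HH_1$. The operator $A-A_1$ is bounded from $\cH$ to $\cH^1$, so it is compact on $\HH_1$. Hence $\e^{tA}$ restricts to a quasi-compact semigroup on $\HH_1$. Such a semigroup is exponentially stable unless its generator has an eigenvalue $z$ with $\operatorname{Re}z\ge0$; see \cite[Section~V.3]{EN}.

An eigenvector $(u,zu)$ satisfies
\begin{align*}
 z^2\norm u_{L^2}^2+z\int a|u|^2+\norm u_{H^1}^2=0 .
\end{align*}
If $\operatorname{Re}z\ge0$, this forces $au=0$. Then $u$ is an eigenfunction of $\Delta$ which vanishes on an open set, so $u=0$. This proves \eqref{eq:linear} for $(s,s')=(0,\delta)$.

The map $A:\cH^{s+1}\to\cH^s$ is an isomorphism for every $s$, and it commutes with $\e^{tA}$. Conjugation by powers of $A$ and interpolation give \eqref{eq:linear} in general. In the same way, the contraction on $\cH$ gives the uniform bounds. Strong convergence follows by density.
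\end{proof}

\subsection{A Morawetz estimate with trapping}

The next proposition is the only a priori bound for large data that we need.

\begin{proposition}\label{prop:morawetz}
Under the hypotheses of Theorem~\ref{thm:main}, there is $\Lambda_0<\infty$ such that every solution with initial state in $\cH$ satisfies, almost surely,
\begin{align*}
 \limsup_{t\to\infty}\frac1t\int_0^t\Bigl(g(u)^{5/4}+\norm{f(u)}_{H^{-1/3}}\Bigr)\dd s\le\Lambda_0 .
\end{align*}
\end{proposition}

\begin{proof}
In case (a) the integrand is bounded. In case (b), write $U=(u,v)$ and
\begin{align*}
 \cD=1+\norm u_{L^4}^4+\norm u_{L^6}^2+\int av^2+\sum_j\la v,b_j\ra^2 .
\end{align*}
Interpolation and the embedding $L^{3/2}\hookrightarrow H^{-1/3}$ give
\begin{align*}
 \norm u_{L^5}^2\le\norm u_{L^4}^{4/5}\norm u_{L^6}^{6/5}\le\cD^{4/5},\qquad
 \norm{u^3}_{H^{-1/3}}\le C\norm u_{L^4}^2\norm u_{L^6}\le C\cD .
\end{align*}
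It is therefore enough to bound the time averages of $\cD$. The It\^o identities below are first derived for smooth data. They extend to $\cH$ because all their terms are continuous on $\cH$.

\emph{Step 1: the multiplier.}
Let $\chi$ be a smooth cutoff, supported in the union of the sets of Definition~\ref{def:elem}, and equal to $1$ on an open neighbourhood $\cN$ of $\{a=0\}$. Then $a$ is bounded below on $M\setminus\cN$. Put $Y=\chi\nabla(\rho^2/2)$, using the Fermi coordinate of each set. By \eqref{eq:fermi}, on $\cN$ we have
\begin{align*}
 \nabla Y(\nabla u,\nabla u)\ge c\bigl(|\partial_\rho u|^2+\rho^2|\partial_\theta u|^2\bigr),\qquad\diver Y\ge1 .
\end{align*}
The operator $\cM u=Yu+\frac12(\diver Y)u$ is skew-symmetric. Integration by parts shows that $\mathcal I_1=\la v,\cM u\ra$ has drift
\begin{align*}
 -\int\nabla Y(\nabla u,\nabla u)-\frac14\int(\diver Y)u^4+\frac14\int\Delta(\diver Y)\,u^2-\la av,\cM u\ra .
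\end{align*}
Similarly, $\mathcal I_2=\la v,au\ra$ has drift
\begin{align*}
 \int av^2-\int a\bigl(|\nabla u|^2+u^2+u^4\bigr)+\frac12\int(\Delta a)u^2-\la av,au\ra .
\end{align*}
Set
\begin{align*}
 \mathcal Q=\int_\cN\bigl(|\partial_\rho u|^2+\rho^2|\partial_\theta u|^2\bigr)+\int a|\nabla u|^2+\int u^4 .
\end{align*}
The contributions of $M\setminus\cN$ and the term $\la av,\cM u\ra$ are bounded by $C\int a(|\nabla u|^2+u^4+v^2)+C\int u^2$. Moreover, $\int u^2\le\eta\int u^4+C_\eta$ for every $\eta>0$. For large $C_1$, the drift of $\mathcal I_1+C_1\mathcal I_2$ is therefore at most
\begin{align*}
 -c\mathcal Q+C\int av^2+C .
\end{align*}

\emph{Step 2: the $L^6$ norm.}
The Sobolev inequality for the Grushin operator \cite{Be} states that
\begin{align*}
 \norm w_{L^6(\R^2)}^2\le C\int_{\R^2}|\partial_\rho w|^2+\rho^2|\partial_\theta w|^2,\qquad w\in C_c^\infty(\R^2).
\end{align*}
We apply it in Fermi charts inside $\cN$, and we use the ordinary Sobolev inequality in charts inside $\{a>0\}$. A partition of unity gives $\norm u_{L^6}^2\le C(1+\mathcal Q)$.

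\emph{Step 3: the martingale term.}
The functional $\mathcal I_3=-\sum_j\la u,b_j\ra\la v,b_j\ra$ has drift
\begin{align*}
 -\sum_j\la v,b_j\ra^2-\sum_j\la u,b_j\ra\la\Delta u-u-u^3-av,b_j\ra
 \le-\sum_j\la v,b_j\ra^2+C\Bigl(1+\int u^4+\int av^2\Bigr).
\end{align*}
The energy $\cE=\frac12\norm U_\cH^2+\frac14\int u^4$ has drift $-\int av^2+\frac12\sum_j\norm{b_j}_{L^2}^2$. Each $|\mathcal I_i|$ is at most $C\cE$. Choose $\eta$ small, and then $C_2$ large. Then $\Psi=C_2\cE+\mathcal I_1+C_1\mathcal I_2+\eta\mathcal I_3$ is nonnegative and satisfies
\begin{align*}
 \Psi(U_t)+c\int_0^t\cD\,\dd s\le\Psi(U_0)+Ct+\mathsf N_t,
\end{align*}
where $\mathsf N$ is a continuous local martingale.

The coefficients of $\mathsf N$ are linear combinations of $\la v,b_j\ra$, $\la u,\cM b_j\ra$, $\la u,ab_j\ra$ and $\la u,b_j\ra$. Hence its quadratic variation is at most $C\int_0^t\cD\,\dd s$. By the exponential martingale inequality,
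\begin{align*}
 \sup_{t\ge0}\Bigl(\mathsf N_t-\frac c2\int_0^t\cD\,\dd s\Bigr)<\infty\qquad\text{almost surely}.
\end{align*}
Thus $\limsup_tt^{-1}\int_0^t\cD\,\dd s\le2C/c$.
\end{proof}

\subsection{Regularity gain and existence of an invariant measure}

For both nonlinearities, the Sobolev embeddings and the product rules in dimension two give
\begin{align}\label{eq:products}
\begin{gathered}
 \norm{f(u)}_{H^{-1/5}}\le C(1+\norm u_{H^{3/5}})^3,\qquad
 \norm{f(u)}_{H^{1/4}}\le C(1+\norm u_{H^{3/4}})^3,\\
 \norm{f(u)}_{H^s}\le C_s(1+\norm u_{H^s})^{C_s}\quad(s>1).
\end{gathered}
\end{align}
Call a random sequence $y_k\ge0$ \emph{tame} if there are deterministic $\alpha\in(0,1]$ and $C<\infty$ such that $\limsup_nn^{-1}\sum_{k<n}y_k^\alpha\le C$ almost surely. A tame sequence grows at most polynomially, and $\{k:y_k>R\}$ has upper density at most $CR^{-\alpha}$.

Sums and positive powers of tame sequences are tame. So is $\sum_{j\le k}\e^{-c(k-j)}y_j$, because $t\mapsto t^\alpha$ is subadditive.

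\begin{proposition}\label{prop:tame}
Assume the hypotheses of Theorem~\ref{thm:main}. For the solution with initial state $U_0\in\cH$, put
\begin{align*}
 y_k(s)=\sup_{k\le t\le k+1}\norm{U_t-\e^{tA}U_0}_{\cH^s}.
\end{align*}
Then $y_k(1/8)$ is tame. If $U_0=0$, then $y_k(s)$ is tame for every $s$. Moreover, $P_t$ has an invariant measure concentrated on $C^\infty\times C^\infty$.
\end{proposition}

\begin{proof}
Split \eqref{eq:mild} into unit time intervals. For $s<s'$, Lemma~\ref{lem:linear} gives
\begin{align}\label{eq:boot}
 y_k(s)\le C\sum_{j\le k}\e^{-c(k-j)}\Bigl(\norm{\omega_j}_E+\int_j^{j+1}\norm{f(u)}_{H^{s'}}\,\dd t\Bigr).
\end{align}
The sequence $\norm{\omega_j}_E$ is tame by the strong law of large numbers. Also, $\e^{tA}U_0$ is bounded in $\cH$.

Proposition~\ref{prop:morawetz} and \eqref{eq:boot} with $s'=-1/3$ show that $y_k(-2/5)$ is tame. This controls $u$ in $H^{3/5}$. By \eqref{eq:products} and \eqref{eq:boot} with $s'=-1/5$, the sequence $y_k(-1/4)$ is tame. This controls $u$ in $H^{3/4}$, and the choice $s'=1/4$ shows that $y_k(1/8)$ is tame.

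If $U_0=0$ and $y_k(s)$ is tame for some $s>0$, then the last bound in \eqref{eq:products} and \eqref{eq:boot} show that $y_k(s+1/2)$ is tame. This proves the second assertion.

Let $\mu_n=n^{-1}\int_0^nP_t(0,\cdot)\,\dd t$. By the reverse Fatou lemma, for every $s>0$,
\begin{align*}
 \limsup_{n\to\infty}\mu_n\{\norm\cdot_{\cH^s}>R\}\le C_sR^{-\alpha_s}.
\end{align*}
Closed balls of $\cH^s$ are compact in $\cH$, so $(\mu_n)$ is tight. Every limit point is invariant by the Krylov--Bogoliubov argument, and it gives full measure to each $\cH^s$.
\end{proof}

\end{document}
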